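\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{teo}[lema]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[On the recognition of simple homotopy types]{On the recognition of simple homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homotopy equivalences provided by Quillen's Theorem A for posets are automatically simple. We prove that, in general, no algorithm decides whether two homotopy equivalent finite complexes have the same simple homotopy type. This holds even if an equivalence is given and the fundamental group is fixed, for instance any infinite polycyclic or virtually free group with nontrivial Whitehead group. For the group $\Z\times \Z/4$ one of the two complexes can be fixed as well. We deduce that there is a closed manifold with abelian fundamental group which cannot be recognized among the manifolds $h$-cobordant to it.
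\end{abstract}

\subjclass[2020]{57Q10, 57R80, 55P15, 03D35, 19B28, 06A07.}

\keywords{Simple homotopy types, Whitehead torsion, self-equivalences, $h$-cobordisms, decision problems, posets}

\maketitle

\section{Introduction}

J.H.C. Whitehead \cite{Whi} attached to each homotopy equivalence between finite complexes with fundamental group $G$ an element of a group $\Wh(G)$, its torsion, which vanishes exactly when the map can be realized by collapses and expansions. This settles the question of when a given \textit{map} is simple. Two \textit{complexes}, however, may have the same simple homotopy type even though the equivalence at hand has nonzero torsion, since there could be a better one.

In combinatorics the difficulty can often be avoided. Barmak \cite{Bar} proved that a map of finite posets which satisfies the hypothesis of Quillen's Theorem A induces a simple homotopy equivalence of order complexes, and he obtained simple versions of the Nerve lemma and of Dowker's Theorem. Conversely, it follows from the work of Barmak and Minian \cite{BM} that two finite posets whose complexes have the same simple homotopy type are joined by a zigzag of maps satisfying that hypothesis or its order dual. It is natural to ask for a general criterion: once two complexes are known to be homotopy equivalent, can one tell whether they are simple homotopy equivalent? We show that this is impossible, already for groups as uncomplicated as $\Z\times\Z/5$.

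\begin{teo} \label{main}
Let $G$ be a finitely presented group with $\Wh(G)\neq 0$. Suppose that the image of some homomorphism $G\to \GL_n(\Z)$ contains a unipotent matrix different from the identity. Then there is no algorithm which, given finite simplicial complexes $X\subseteq X'$ with fundamental group $G$ such that the inclusion is a homotopy equivalence, decides whether $X$ and $X'$ have the same simple homotopy type.
\end{teo}

The first hypothesis is clearly necessary. The second holds whenever a subgroup of finite index maps onto $\Z$, as one sees by inducing a unipotent representation of degree two. In particular it holds for infinite polycyclic and infinite virtually free groups. It also holds for $\mathrm{SL}_n(\Z)$, $n\ge 2$, and for the groups which map onto it. For some abelian groups more is true.

\begin{teo} \label{fixed}
There exist a finite simplicial complex $X$ with fundamental group $\Z\times \Z/4$ and a computable sequence of finite simplicial complexes $X_e$, all of which deformation retract to $X$, such that no algorithm decides whether $X_e$ has the simple homotopy type of $X$.
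\end{teo}

Taking face posets, we obtain a finite poset $P$ such that it is undecidable whether a poset with the same homotopy type, at the level of complexes, can be reached from $P$ by applications of Theorem A. It also follows that no computable function of the sizes of the complexes bounds the number of collapses and expansions needed to go from $X$ to a simple homotopy equivalent complex. The main consequence concerns manifolds.

\begin{teo} \label{manifold}
For every sufficiently large $n$ there exist a closed smooth $n$-manifold $M$ with fundamental group $\Z\times\Z/4$ and a computable sequence of triangulated smooth manifolds $M_e$, all $h$-cobordant to $M$, such that no algorithm decides whether $M_e$ is diffeomorphic to $M$. The same is true with ``diffeomorphic'' replaced by ``PL homeomorphic'', ``homeomorphic'' or ``simple homotopy equivalent''.
\end{teo}

By the product formula \cite{KS} and the $s$-cobordism theorem, all the manifolds $M_e\times S^1$ are diffeomorphic. Thus it is also undecidable whether a factor $S^1$ can be cancelled.

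The classical unsolvability results, from Markov's theorem \cite{Mar} to the recent proof by Macmanus and Vankov \cite{MV} that contractibility of $2$-complexes is undecidable, place the difficulty in the fundamental group. In the opposite direction, Nabutovsky and Weinberger \cite{NW} showed that simply connected manifolds of dimension at least five can be recognized among simply connected manifolds. In our examples the group, the homotopy type and the torsion of one equivalence are all known. What cannot be determined is the set of torsions of the self-equivalences. The role of this set is well known (see \cite[\S 24]{Coh}), and it was studied for products of a circle and a lens space by Nagy, Nicholson and Powell \cite{NNP}.

The key point of our approach is a complex in which a prescribed automorphism of a homology module can be realized by a self-equivalence only if a given polynomial has an integer zero. Diophantine equations were encoded in loop space homology by Anick \cite{Ani}, and in Whitehead products by \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW}. Here the unknowns of the equation are the positions of certain spheres in the universal cover. For Theorem \ref{fixed} we add the transfer argument which Farrell \cite{Far} used to study Nil groups.

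Our complexes have bounded but very large dimension, and the method gives no information on low dimensional questions such as the Andrews-Curtis conjecture. We also do not settle the problem for the groups which fail the second hypothesis of Theorem \ref{main}, finite groups among them.

\section{Preliminaries}

All complexes are connected and based at a vertex, and self-equivalences are taken to be cellular. We refer to \cite{Coh, Mil} for simple homotopy theory. The class in $\Wh(G)$ of an invertible matrix $A$ over $\Z G$ is denoted by $[A]$. Recall that $\tau(gf)=\tau(g)+g_*\tau(f)$.

Let $X$ be a finite complex with fundamental group $G$. We denote by $T(X)\subseteq \Wh(G)$ the set of torsions of the self-equivalences of $X$, and by $T_0(X)$ the subgroup of torsions of those which induce the identity on $G$. If $\mathrm{Aut}(G)$ is finite, the composition formula shows that $T(X)$ is a finite union of cosets of $T_0(X)$.

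\begin{lema} \label{orbit}
Let $j:X\to X'$ be a homotopy equivalence of finite complexes with $\tau(j)=j_*\tau$. Then $X$ and $X'$ have the same simple homotopy type if and only if $-\tau\in T(X)$.
\end{lema}
\begin{proof}
Up to homotopy, the equivalences $X\to X'$ are the maps $jf$ with $f$ a self-equivalence of $X$, and $\tau(jf)=j_*(\tau+\tau(f))$.
\end{proof}

If $\tau$ is represented by a matrix of size $r$, we can wedge $r$ spheres $S^3$ to $X$ and attach $r$ cells of dimension $4$ so as to obtain a complex $X[\tau]\supseteq X$ for which the inclusion is a homotopy equivalence with torsion $\tau$.

Note that if $X$ has no cells of dimension $n+1$, every self-equivalence of $X$ restricts to a self-equivalence of the $n$-skeleton. In the other direction we have the following standard fact.

\begin{lema} \label{extend}
Let $Y'$ be obtained from $Y$ by attaching $n$-cells, $n\ge 3$. Let $C=\pi_n(Y',Y)$ be the free $\Z G$-module on these cells and $\partial: C\to \pi_{n-1}(Y)$ the boundary map. If $f$ is a self-equivalence of $Y$ which induces the identity on $G=\pi_1(Y)$ and $E$ is an automorphism of $C$ such that $f_*\partial=\partial E$, then $f$ extends to a self-equivalence of $Y'$ which induces $E$.
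\end{lema}
\begin{proof}
For each cell $\sigma$, the class $E\sigma$ is represented by a map of the disk whose restriction to the boundary is the attaching map of $\sigma$ followed by $f$. These maps define the extension. By the five lemma it induces an isomorphism in the homology of the universal cover.
\end{proof}

We will describe complexes by generators and relations. Fix a finite $2$-complex $K$ with one vertex and fundamental group $G$, and an even integer $m\ge 4$. For a space $Y$, we say that the elements of $\pi_{md+1}(Y)=\pi_{md}(\Omega Y)$, $d\ge 1$, have \textit{weight} $d$. The Samelson product $[\ ,\ ]$, which up to sign is the Whitehead product, adds weights. Since $m$ is even, it is bilinear, antisymmetric and satisfies the Jacobi identity \cite[Chapter X]{GW}. It is preserved by the action of $\pi_1(Y)$. We write
$$s_1s_2\cdots s_j\cdot z=[s_1,[s_2,\ldots ,[s_j,z]\ldots ]],$$
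and extend this notation linearly to noncommutative polynomials in the $s_i$. The Jacobi identity reads $ss'\cdot z=[s,s']\cdot z+s's\cdot z$.

A \textit{presentation} $\p$ consists of finitely many generators, each with a positive integer weight, and finitely many relations. A relation is a homogeneous integer combination of iterated brackets of symbols $gs$, where $g\in G$ and $s$ is a generator. Let $\g(\p)$ be the graded Lie algebra over $\Q$ generated by the symbols $gs$, subject to all the $G$-translates of the relations. Let $Y(\p)$ be the finite complex obtained by wedging to $K$ a sphere $S^{md+1}$ for each generator of weight $d$, and attaching to this wedge an $(md+2)$-cell along each relation of weight $d$. Finally, let $BG\supseteq K$ be an aspherical complex with $2$-skeleton $K$ and put $Y(\p)^+=Y(\p)\cup_K BG$.

\begin{prop} \label{lie}
The natural map $\g(\p)_d\to \pi_{md+1}(Y(\p)^+)\otimes \Q$ is an isomorphism for $d<m$.
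\end{prop}
\begin{proof}
Collapse the contractible subcomplex $\widetilde{BG}$ in the universal cover of $Y(\p)^+$. The result is a wedge of spheres, one for each symbol $gs$, with a cell attached along each translate of a relation. By Quillen's theory \cite{Qui} (see \cite[\S 24]{FHT}, and pass to the limit over finite subcomplexes), its rational homotopy Lie algebra is the homology of the free graded Lie algebra on the spheres and the cells. Each of these has degree one less than its dimension, the spheres are cycles and the differential of a cell is the corresponding relation. A bracket of total weight $d'$ which involves $j$ cells has degree $md'+j$, where $j\le d'$. Therefore, for $d<m$, the brackets of degree $md$ are those of weight $d$ with no cells, and the brackets of degree $md+1$ are those of weight $d$ with exactly one cell. The homology in degree $md$ is then $\g(\p)_d$.
\end{proof}

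A self-equivalence $f$ of $Y(\p)$ preserves $K$, so it extends to a self-map of $Y(\p)^+$. Hence it induces linear maps $\varphi:\g(\p)_d\to\g(\p)_d$ for $d<m$, which preserve brackets.

The group $G$ acts on the functions $p:G\to \Z$ by $(gp)(g')=p(g^{-1}g')$. We say that $p$ is \textit{representative} if its translates span a finite dimensional space over $\Q$. They then generate a free abelian group of finite rank, since evaluation at a suitable finite subset of $G$ is injective on that space. Sums and products of representative functions are representative.

\begin{lema} \label{height}
If the image of a homomorphism $G\to\GL_n(\Z)$ contains a unipotent matrix different from the identity, there is a surjective representative function $h:G\to \Z$.
\end{lema}
\begin{proof}
Suppose that $t\in G$ acts by such a matrix. Choose $z\in \Z^n$ with $(t-1)z\neq 0$ and $(t-1)^2z=0$, and a homomorphism $\lambda:\Z^n\to\Z$ with $r=\lambda((t-1)z)>0$. The function $h_0(g)=\lambda(gz-z)$ is representative and $h_0(t^i)=ri$ for every $i\in \Z$. The characteristic function $\chi$ of the set where $r$ divides $h_0$ factors through $\GL_n(\Z/r)$, so it is representative too. Take $h=\chi h_0/r$.
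\end{proof}

\section{The complex associated to a polynomial} \label{construction}

The construction depends on the following data.

\begin{enumerate}
\item[(a)] A surjective representative function $h:G\to\Z$.
\item[(b)] A polynomial $Q=\sum Q_{i_1\ldots i_k j}\,\xi_1^{i_1}\cdots\xi_k^{i_k}\eta^j$ with integer coefficients, symmetric in $\xi_1,\ldots,\xi_k$, where $k\ge 3$.
\item[(c)] Two finitely generated $G$-invariant groups $F,F'$ of functions $G\to \Z$. Both contain the constants, $F$ contains $h^i$ for $i\le \deg_{\xi_1}Q$, and $F'$ contains $h^j$ for $j\le \deg_\eta Q$.
\item[(d)] A free $\Z G$-module $I$ with a finite basis $\B$, two non-empty subsets $\B_1,\B_2\subseteq \B$, and nonzero free direct summands $I_1,\ldots,I_q$ of $I$ with chosen bases, $q\ge 1$.
\end{enumerate}

We say that $g\in G$ is \textit{soluble} if $Q(\xi_1,\ldots,\xi_k,h(g))$ has an integer zero. Fix an odd integer $\ell>4k+8+2q$ and an even integer $m>2\ell$. We define presentations $\p_0\subseteq\p_1\subseteq\ldots\subseteq\p_{q+3}$.

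\medskip

The generators of $\p_0$ are
\begin{itemize}
\item $a$, $u$, and $w(p)$ for $p$ in a basis of $F$, all of weight $2$;
\item $b$, $c$, and $w'(p')$ for $p'$ in a basis of $F'$, all of weight $4$;
\item $c_i$, of weight $4k+8+2i$, for $1\le i\le q$.
\end{itemize}
We extend $w$ and $w'$ linearly to $F$ and $F'$, and write $a_g=ga$, $b_g=gb$. The relations say first that the generators $g$ of $G$ fix $u$, $c$ and the $c_i$, and that $gw(p)=w(gp)$ and $gw'(p')=w'(gp')$. The same then holds for every $g\in G$. The remaining relations say that $u$, $w(p)$ and $w'(p')$ have zero bracket with $b$ and with $c$, and that
$$[u,a]=c,\qquad [w(p),a]=p(1)b,\qquad [w'(p'),a]=0.$$
By translation and linearity, for all $g\in G$, $p\in F$ and $p'\in F'$ the elements $u$, $w(p)$, $w'(p')$ have zero bracket with $b_g$ and $c$, and
\begin{equation} \label{rel0}
[u,a_g]=c,\qquad [w(p),a_g]=p(g)b_g,\qquad [w'(p'),a_g]=0.
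\end{equation}

To obtain $\p_1$ we add the elements of $\B$ as generators of weight $\ell$. For each $y\in\B_2$ we add the instances of
\begin{equation} \label{rel1}
u\cdot gy=0,\qquad w(p)\cdot gy=0,\qquad w'(p')\cdot gy=p'(g)\,c\cdot gy
\end{equation}
in which $g=1$ and $p,p'$ are basis elements. Again (\ref{rel1}) follows for all $g$, $p$ and $p'$.

Consider now the noncommutative polynomials
$$\Delta=u^kw'(1)+\sum Q_{i_1\ldots i_k j}\,w(h^{i_1})\cdots w(h^{i_k})w'(h^j),\qquad D=b\Delta,\qquad v=k!\,bc^{k+1}.$$
The weights of $D$ and $v$ are $2k+8$ and $4k+8$. To obtain $\p_2$ we add a generator $z_x$ of weight $\ell+2k$ for each $x\in\B_1$. To obtain $\p_3$ we add the relations
$$\rho_x=D\cdot z_x-v\cdot x\qquad (x\in\B_1).$$
Lastly, for $1\le i\le q$, we obtain $\p_{i+3}$ by adding the relations $c_i\cdot\beta$, with $\beta$ in the basis of $I_i$.

Put $Y_j=Y(\p_j)$, take an odd integer $s>\dim Y_{q+3}+1$, and define
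$$X=Y_{q+3}\cup (Y_{q+2}\times S^s),$$
where the two pieces meet in $Y_{q+2}\times\{*\}$. The purpose of the factor $S^s$ is to cancel all torsion except that coming from $I_q$. Each $Y_j$ is a skeleton of $X$, and $X$ has no cells in the next dimension. Thus a self-equivalence of $X$ restricts to a self-equivalence of every $Y_j$.

\medskip

Let $U$ be the universal enveloping algebra of $\g(\p_0)$. All the weights we will consider are smaller than $2\ell$. The generators of $\p_0$ have even weight, and the others have odd weight at least $\ell$. So, in weights smaller than $2\ell$, the even part of $\g(\p_j)$ is $\g(\p_0)$, and the odd part is the $U$-module presented by the translates of the generators and relations in $\p_j\smallsetminus\p_0$. We denote this module by $L$ when $j=1$. Each of the relations (\ref{rel1}) involves only one generator of $L$, and therefore
\begin{equation} \label{sum}
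L=\bigoplus_{g\in G,\ \beta\in\B}U\cdot g\beta ,
\end{equation}
the summands with $\beta\notin\B_2$ being free. For $j=2$ the module is the direct sum of $L$ and the free $U$-module on the symbols $gz_x$.

\begin{lema} \label{dio}
Let $g\in G$ and $y\in\B_2$.
\begin{enumerate}
\item[(i)] If $g$ is soluble, there is a homotopy class $\zeta$ of weight $\ell+2k$ in $Y_1$ such that $D\cdot \zeta=v\cdot gy$.
\item[(ii)] If $g$ is not soluble, then $v\cdot gy\notin D\cdot L$.
\item[(iii)] The translates of $D$ by different elements of $G$ are nonzero and non-proportional in $U$.
\end{enumerate}
\end{lema}
\begin{proof}
The Jacobi identity, (\ref{rel0}) and (\ref{rel1}) give
\begin{equation} \label{key}
\Delta\cdot(a_{g_1}\cdots a_{g_k}\cdot gy)=k!\,\big(c^{k+1}+Q(h(g_1),\ldots,h(g_k),h(g))\,b_{g_1}\cdots b_{g_k}c\big)\cdot gy.
\end{equation}
Indeed, $w'(h^j)$ passes through the letters $a_{g_i}$ and replaces $gy$ by $h(g)^jc\cdot gy$. Each of the other $k$ factors in a term of $\Delta$ then acts as a derivation which transforms one letter $a_{g_i}$. The $k!$ ways of matching factors with letters contribute equally, since $Q$ is symmetric. As $h$ is surjective, (i) follows.

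Let $\mathcal{A}$ be the free associative $\Q$-algebra on $c$ and the letters $a_{g'},b_{g'}$, $g'\in G$. We make $\mathcal{A}\otimes I$ into a $U$-module. These letters act by left multiplication and the $c_i$ act by zero. The elements $u$ and $w(p)$ act through the derivations of $\mathcal{A}$ which send $a_{g'}$ to $c$ and to $p(g')b_{g'}$ respectively, and kill the other letters. The element $w'(p')$ sends $\alpha\otimes g'\beta$ to $p'(g')\,\alpha c\otimes g'\beta$. The relations of $\p_0$ and (\ref{rel1}) are satisfied, so there is a homomorphism $L\to\mathcal{A}\otimes I$ which maps $g'\beta$ to $1\otimes g'\beta$.

Suppose that $v\cdot gy\in D\cdot L$. Taking the component of $gy$ and cancelling $b$, we find $\alpha\in\mathcal{A}$ with $\Delta(\alpha\otimes gy)=k!\,c^{k+1}\otimes gy$. The operator $\Delta$ increases the length of words by one and kills the words with fewer than $k$ letters $a_{g'}$. We may assume then that $\alpha$ is a combination of distinct words $a_{g_1}\cdots a_{g_k}$. By (\ref{key}), the coefficients add up to $1$, and a coefficient can be nonzero only if $Q(h(g_1),\ldots,h(g_k),h(g))=0$. This proves (ii).

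Finally, the translate of $D$ by $g'$ maps $a^k\otimes y$ to $b_{g'}(k!\,c^{k+1}+rb^kc)\otimes y$ for some integer $r$. These elements are linearly independent, and (iii) follows.
\end{proof}

\section{Self-equivalences and their torsion}

We keep the notation of Section \ref{construction}. The module $I$ is the group of cellular chains of the universal cover $\widetilde{X}$ in dimension $m\ell+1$, and there are no cells in the adjacent dimensions. A self-equivalence $f$ of $X$ thus induces an automorphism $A$ of $I$, which is semilinear with respect to the induced automorphism of $G$. By the naturality of the Hurewicz map, $\varphi$ coincides with $A$ on $\g(\p_j)_\ell=I\otimes\Q$ for $j\ge 1$.

\begin{prop} \label{torsion}
Let $f$ be a self-equivalence of $X$. Then $A(I_i)=I_i$ for every $i$, and $\tau(f)$ is the class of the matrix of $A|_{I_q}$, up to a sign which does not depend on $f$.
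\end{prop}
\begin{proof}
The chain module of the pair $(Y_{i+3},Y_{i+2})$ is $I_i$, with attaching homomorphism $\beta\mapsto c_i\cdot\beta$. If $C_i$ is the automorphism induced by $f$ on this module, then $\varphi(c_i)\cdot A\beta=c_i\cdot C_i\beta$ in $\g(\p_{i+2})$ for every $\beta\in I_i$. Map the odd part of $\g(\p_{i+2})$ to $\Q[c_i]\otimes I$, letting the other generators of $\p_0$ act by zero and sending the $gz_x$ to zero. This respects the relations of $\p_{i+2}$, and $\varphi(c_i)$ acts as $\lambda c_i$ for some $\lambda\in\Q$. Hence $C_i=\lambda A|_{I_i}$. Now $I_i$ and $A(I_i)$ are direct summands of the free abelian group $I$ with the same rational span. Therefore they are equal and $\lambda=\pm 1$.

The cellular chain complex of $\widetilde X$ is the direct sum of three complexes lying in separated ranges of dimensions: $C_*(\widetilde Y_{q+2})$, the module $I_q$, and a copy of $C_*(\widetilde Y_{q+2})$ shifted by $s$. The torsion of $f$ is the sum of the torsions of the three induced chain equivalences. The group $H^s(X;\Z)$ is infinite cyclic, so $f$ preserves a generator up to sign. Cap product with this generator identifies the third summand with the first, and it commutes with $f$ up to sign and equivariant chain homotopy. Since $s$ is odd, the contributions of these two summands cancel. What remains is the contribution of $C_q=\pm A|_{I_q}$.
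\end{proof}

The next result is the obstruction. It requires no knowledge of the effect of $f$ on $Y_0$.

\begin{prop} \label{obstruction}
Let $f$ be a self-equivalence of $X$. There exist $g_0\in G$, $v'\in U$ and, for each $x\in\B_1$, a nonzero integer combination $\hat x$ of elements of $\B_1$, such that
$$v'\cdot g_0^{-1}Ax-v\cdot\hat x\in D\cdot L.$$
\end{prop}
\begin{proof}
Since $f$ induces an automorphism of the chain module of $(Y_3,Y_2)$, we have
\begin{equation} \label{rows}
\varphi(\rho_x)=\sum_{x'\in\B_1,\ g\in G}E_{xx'}(g)\,g\rho_{x'}
\end{equation}
in $\g(\p_2)$, where the $E_{xx'}(g)$ are integers and, for each $x$, they are not all zero. Write $\varphi(z_x)=\sum Z_{xx'}(g)\,gz_{x'}+\zeta_x$, with $Z_{xx'}(g)\in\Q$ and $\zeta_x\in L$. Let $\varphi(D),\varphi(v)\in U$ be the result of applying $\varphi$ to each letter of $D$ and $v$. The left hand side of (\ref{rows}) is $\varphi(D)\cdot\varphi(z_x)-\varphi(v)\cdot Ax$. Comparing the coefficients of $gz_{x'}$ we get
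$$Z_{xx'}(g)\,\varphi(D)=E_{xx'}(g)\,gD.$$
By Lemma \ref{dio} (iii), there is exactly one element $g_0\in G$ for which some $E_{xx'}(g_0)$ is nonzero, and $\varphi(D)$ is a rational multiple of $g_0D$. Put $\hat x=\sum_{x'}E_{xx'}(g_0)x'$. The component of (\ref{rows}) in $L$ is
$$\varphi(D)\cdot\zeta_x-\varphi(v)\cdot Ax=-g_0(v\cdot\hat x).$$
Translating by $g_0^{-1}$ we obtain the statement, with $v'=g_0^{-1}\varphi(v)$.
\end{proof}

\begin{prop} \label{realization}
Let $A$ be a $\Z G$-linear automorphism of $I$ with $A(I_i)=I_i$ for every $i$. Suppose that for each $x\in\B_1$, $Ax-x$ is an integer combination of elements $gy$ with $y\in\B_2$ and $g$ soluble. Suppose moreover that either $A$ fixes every element of $\B_2$, or $\B_2=\B$ and $F'$ consists of the constants. Then $A$ is induced by a self-equivalence of $X$.
\end{prop}
\begin{proof}
Take the identity on $Y_0$, and use $A$ to define the map on the spheres of $\B$. If $A$ fixes $\B_2$, this map extends to a self-equivalence of $Y_1$ by Lemma \ref{extend} with $E=1$. In the other case, the chain modules of the relations (\ref{rel1}) of weights $\ell+2$ and $\ell+4$ are $(\Z u\oplus w(F))\otimes I$, with the diagonal action, and $I$. The attaching homomorphisms are $\omega\otimes\beta\mapsto\omega\cdot\beta$ and $\beta\mapsto(w'(1)-c)\cdot\beta$. Lemma \ref{extend} applies with $E=1\otimes A$ and then with $E=A$.

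By Lemma \ref{dio} (i) there are homotopy classes $\zeta_x$ in $Y_1$ with $D\cdot\zeta_x=v\cdot(Ax-x)$. Extend the map to a self-equivalence of $Y_2$ by $z_x\mapsto z_x+\zeta_x$. Then $\rho_x$ is sent to $D\cdot z_x+v\cdot(Ax-x)-v\cdot Ax=\rho_x$, so the map extends to $Y_3$. It extends to $Y_{i+3}$ with $E=A|_{I_i}$. On $Y_{q+2}\times S^s$ we take its product with the identity.
\end{proof}

\section{An unsolvable problem}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}: for every recursively enumerable set $S\subseteq\Z$ there is an integer polynomial $Q(\xi_1,\ldots,\xi_k,\eta)$ such that $S$ is the set of integers $e$ for which $Q(\xi_1,\ldots,\xi_k,e)$ has an integer zero. Adding variables and then multiplying together the polynomials obtained by permuting the $\xi_i$, we can assume that $k\ge 3$ and that $Q$ is symmetric in the $\xi_i$. We then say that $Q$ \textit{defines} $S$.

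The CW-complexes below can be replaced effectively by simplicial complexes of the same dimension and simple homotopy type. Their attaching maps are explicit sums of iterated Whitehead products of translates of spheres, for which one can write down simplicial representatives (cf. \cite{CKMVW}), and cells are replaced by simplicial mapping cones as in \cite[\S 7]{Coh}.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $Q$ define a recursively enumerable set $S$ which is not recursive. Take $h$ as in Lemma \ref{height}, let $F$ be generated by the translates of the $h^i$ with $0\le i\le\deg Q$, and let $F'$ be the constants. Choose a nonzero $\tau\in\Wh(G)$, represented by a matrix of size $r$. Put $I=\Z G^r$, $\B_1=\B_2=\B$, $q=1$ and $I_1=I$. For $e\in\Z$, let $X_e$ be the complex associated to these data and to the polynomial $Q(\xi_1,\ldots,\xi_k,e)$, in which $\eta$ does not occur. Only the coefficients of $\Delta$ depend on $e$, so the pair $X_e\subseteq X_e[\tau]$ can be computed from $e$. It suffices to prove that these two complexes have the same simple homotopy type if and only if $e\in S$.

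If $e\in S$, every element of $G$ is soluble. By Proposition \ref{realization}, every automorphism of $I$ is induced by a self-equivalence of $X_e$. By Proposition \ref{torsion}, $-\tau\in T(X_e)$, and Lemma \ref{orbit} applies.

Suppose that $e\notin S$. Since $F'$ consists of constants, the relations (\ref{rel1}) are the same for all the generators $g\beta$. Hence $L=V\otimes I$ for a cyclic $U$-module $V$, with $U$ acting on the first factor. By Lemma \ref{dio} (ii), the class of $v$ in the vector space $V/DV$ is nonzero. Let $f$ be a self-equivalence of $X_e$. Proposition \ref{obstruction} gives
$$v'\otimes g_0^{-1}Ax=v\otimes\hat x\neq 0\qquad\textrm{in }(V/DV)\otimes I$$
for every $x\in\B$. Thus $g_0^{-1}Ax$ is a rational multiple of $\hat x$. This means that the matrix of $A$ is $g_0$ times an integer matrix, which is invertible over $\Z$ as one sees by applying the augmentation. Its class in $\Wh(G)$ is zero, and $\tau(f)=0$ by Proposition \ref{torsion}. Therefore $T(X_e)=\{0\}$ and, by Lemma \ref{orbit}, $X_e$ and $X_e[\tau]$ have different simple homotopy types.
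\end{proof}

\section{One complex and one manifold}

In this section $G=\Z\times\Z/4$. We write $R=\Z[\Z/4]$ and $\Z G=R[t,t^{-1}]$. Let $NK_1(R)$ be the kernel of the map $K_1(R[t])\to K_1(R)$ given by $t\mapsto 0$. Its elements are the classes of the matrices $1+Bt$ with $B$ nilpotent over $R$. By the Bass-Heller-Swan decomposition, the substitutions $t\mapsto t$ and $t\mapsto t^{-1}$ induce an injection $NK_1(R)\oplus NK_1(R)\to\Wh(G)$ (see \cite[Chapter XII]{Bas}). The only other fact we need about $R$ is that $NK_1(R)\neq 0$ (see \cite{Wei}).

Choose a nilpotent matrix $B$ over $R$, of size $r$, such that the class $\kappa$ of $1+Bt$ in $NK_1(R)$ is nonzero. Replacing $B$ by its highest power with this property, we can assume that $1+B^jt$ has trivial class for every $j\ge 2$. Substituting $\rho t^i$ for $t$ we deduce that
\begin{equation} \label{higher}
[1+\rho t^iB^j]=0\in\Wh(G)\qquad (\rho\in R,\ i\in\Z,\ j\ge 2).
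\end{equation}
Fix $n_0\ge 2$ with $B^{n_0}=0$. Let $\Pi$ be the set of primes $e\ge n_0$ such that $e\kappa\neq 0$. It contains all but finitely many primes. Fix a recursively enumerable subset $S\subseteq\Pi$ which is not recursive. For $e\in\Pi$ put $\tau_e=[1+t^eB]$. Denote by $\sigma\mapsto\overline\sigma$ the involution of $\Wh(G)$ given by conjugate transposition, and let $H$ be the subgroup generated by the classes $[1+\rho t^eB]$, with $\rho\in R$ and $e\in S$, and by their conjugates.

\begin{lema} \label{cosets}
Let $\epsilon\in\{0,1,-1\}$. The elements $\tau_e+\epsilon\overline{\tau}_e$ with $e\in\Pi\smallsetminus S$ lie in different cosets of $H$.
\end{lema}
\begin{proof}
Let $e\in\Pi\smallsetminus S$ and let $\tr_e$ be the transfer to the Whitehead group of the subgroup $\langle t^e\rangle\times\Z/4$, which is isomorphic to $G$. Suppose that $N$ is a matrix over $R$ with $N^{n_0}=0$ and that $e$ does not divide $i$. As an endomorphism of a free $R[t^e,t^{-e}]$-module, $t^iN$ permutes cyclically the $e$ summands corresponding to the residues of the exponent of $t$. Block elimination reduces $1+t^iN$ to $1\pm t^{ie}N^e=1$. Hence $\tr_e$ vanishes on $H$, and on $\tau_{e'}$ and $\overline\tau_{e'}$ for every $e'\in\Pi$ different from $e$. On the other hand, $\tr_e(\tau_e)$ is the element $e\kappa\neq 0$ of the first copy of $NK_1(R)$, while $\tr_e(\overline\tau_e)$ lies in the second copy. So $\tr_e(\tau_e+\epsilon\overline\tau_e)\neq 0$.
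\end{proof}

\begin{prop} \label{nil}
There is a finite complex $X$ with fundamental group $G$ such that $T_0(X)\subseteq H$ and $\pm\tau_e\in T(X)$ for every $e\in S$.
\end{prop}
\begin{proof}
Let $h:G\to\Z$ be the projection, let $Q$ define $S$, and let $F=F'$ be the group of integer polynomials in $h$ of degree at most $\deg Q$. Thus $g$ is soluble if and only if $h(g)\in S$.

Consider the commutative ring $\Lambda=\Z G[\nu]/(\nu^{n_0})$ and the $\Lambda$-module $I=J_0\oplus J_1\oplus J_2\oplus J_3$, where $J_0=J_1=\Lambda$, $J_2=\Lambda/(\nu^2)$, and $J_3=\Z G^r$ with $\nu$ acting by $B$. Let $\B$ be the obvious $\Z G$-basis, let $x,y$ be the basis elements $1,\nu$ of $J_2$, and put $\B_1=\{x\}$, $\B_2=\{y\}$. As summands $I_1,\ldots,I_q$ we take the four modules $J_i$ and the graphs of the $\Lambda$-homomorphisms from $J_0$ which send $1$ to $1\in J_1$, to $\nu\in J_1$, to $x\in J_2$, and to each basis element of $J_3$. We order them so that $I_q=J_3$. Let $X$ be the associated complex.

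The $\Z G$-linear automorphisms $A$ of $I$ which preserve all these summands are the multiplications by units $\lambda$ of $\Lambda$. Indeed, $A$ is a direct sum of automorphisms $A_i$ of the $J_i$ which commute with the homomorphisms above. The first two homomorphisms show that $A_1=A_0$ and that $A_0$ commutes with $\nu$, so $A_0$ is multiplication by a unit $\lambda$. The images of the others span $J_2$ and $J_3$, so $A_2$ and $A_3$ are multiplication by $\lambda$ as well.

If $e\in S$ and $\lambda=(1+t^e\nu)^{\pm1}$, then $Ay=y$ and $Ax-x=\pm t^ey$. By Propositions \ref{realization} and \ref{torsion}, $\pm\tau_e\in T(X)$.

Now let $f$ be a self-equivalence which induces the identity on $G$, and take $g_0$ and $v'$ as in Proposition \ref{obstruction}. By Proposition \ref{torsion}, $g_0^{-1}A$ is multiplication by a unit $\lambda=\lambda_0+\lambda_1\nu+\ldots$, where $\lambda_i=\sum_g\lambda_i(g)g\in\Z G$. For some integer $E\neq 0$ we have
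$$v'\cdot(\lambda_0x+\lambda_1y)-E\,v\cdot x\in D\cdot L.$$
We examine the components in the decomposition (\ref{sum}). Those of the free summands $U\cdot gx$ give
$$\lambda_0(1)v'-Ev\in DU,\qquad \lambda_0(g)v'\in DU\quad (g\neq 1).$$
Since some element of $G$ is not soluble, Lemma \ref{dio} (ii) implies that $v\notin DU$. It follows that $v'$ is a nonzero rational multiple of $v$ modulo $DU$, and that $\lambda_0(g)=0$ for $g\neq1$. As $\lambda_0$ is a unit, $\lambda_0=\pm1$. The component of $gy$ now gives $\lambda_1(g)\,v\cdot gy\in D\cdot L$. By Lemma \ref{dio} (ii) again, $\lambda_1(g)=0$ unless $h(g)\in S$.

Therefore $\pm\lambda$ is a product of units $1+\rho t^e\nu$, with $\rho\in R$ and $e\in S$, and an element of $1+\nu^2\Lambda$. The latter is a product of units $1+\rho t^i\nu^j$ with $j\ge 2$, as one sees by removing one power of $\nu$ at a time. By (\ref{higher}), the class of $\lambda$ acting on $J_3$ lies in $H$. By Proposition \ref{torsion}, $\tau(f)\in H$.
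\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{fixed}}]
Take $X$ as in Proposition \ref{nil} and put $X_e=X[\tau_e]$ for $e\in\Pi$. By Lemma \ref{orbit}, $X_e$ has the simple homotopy type of $X$ if and only if $-\tau_e\in T(X)$. This holds for every $e\in S$. Since $\mathrm{Aut}(G)$ is finite, $T(X)$ is contained in a finite union of cosets of $H$, so by Lemma \ref{cosets} it holds for only finitely many $e\in\Pi\smallsetminus S$. A set which differs from $S$ in finitely many elements is not recursive.
\end{proof}

For manifolds we need the uniqueness of stable thickenings \cite[\S 5]{Wal}. Let $N$ and $N'$ be compact parallelizable smooth manifolds of the same dimension, at least $\max(6,2d+1)$, each with connected boundary whose inclusion induces an isomorphism of fundamental groups. If both have the simple homotopy type of the same $d$-dimensional complex, then they are diffeomorphic.

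\begin{proof}[\textbf{Proof of Theorem \ref{manifold}}]
Let $X\subseteq X_e$ be the simplicial complexes of Theorem \ref{fixed}. They all have the same dimension $d>4$. Let $n\ge 2d+2$. Embed $X_e$ linearly in $\R^{n+1}$ and take regular neighborhoods $N\subseteq\mathrm{int}(N_e)$ of $X$ and $X_e$, which can be chosen smooth \cite{Hir}. Put $M=\partial N$ and $M_e=\partial N_e$. A triangulation of $M_e$ can be computed from $e$. By general position $M$ and $M_e$ have fundamental group $G$, and by the uniqueness of thickenings $M$ does not depend on $e$.

By general position, excision and duality, $N_e\smallsetminus\mathrm{int}(N)$ is an $h$-cobordism from $M$ to $M_e$ with torsion $\tau_e$. By the duality formula \cite[\S 10]{Mil}, the induced homotopy equivalence $M\to M_e$ has torsion $\tau_e+\epsilon\overline\tau_e$, where $\epsilon=\pm1$ depends only on $n$.

If $e\in S$, then $X$ and $X_e$ have the same simple homotopy type. Hence $N$ and $N_e$ are diffeomorphic, and so are $M$ and $M_e$.

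We claim that $T_0(M)\subseteq H$. The manifold $N$ is diffeomorphic to the product of an interval and a regular neighborhood of $X$ in $\R^n$, so $M$ is the double of this neighborhood. Therefore $M$ has the simple homotopy type of a complex obtained from $X$ by attaching cells of dimensions at least $n-d\ge d+2$. The chain complex of its universal cover is the direct sum of a lower part $C_*(\widetilde X)$ and an upper part. A self-equivalence $f$ which induces the identity on $G$ restricts to a self-equivalence of $X$, with some torsion $\sigma\in H$. Cap product with the fundamental class is a chain equivalence from the dual of the lower part to the upper part, and $f$ preserves the fundamental class up to sign. Under this equivalence, the map induced by $f$ on the upper part corresponds, up to sign and chain homotopy, to the inverse of the dual of the map induced on the lower part. Thus $\tau(f)=\sigma\pm\overline\sigma\in H$, and the claim follows.

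Consequently $T(M)$ is contained in a finite union of cosets of $H$. By Lemmas \ref{orbit} and \ref{cosets}, $M_e$ has the simple homotopy type of $M$ for only finitely many $e\in\Pi\smallsetminus S$. Homeomorphisms are simple homotopy equivalences by Chapman's theorem \cite{Cha}. So, for each of the four relations in the statement, the set of $e\in\Pi$ such that $M_e$ is related to $M$ differs from $S$ in finitely many elements, and it is not recursive.
\end{proof}

\end{document}
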